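\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ctf}{c_{\mathrm{TF}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Optimal semiclassical bounds for eigenvalue sums with $H^1$ potentials, and the gradient correction to the Thomas--Fermi energy}
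\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Schr\"odinger operators $-\hbar^2\Delta+V$ in dimension $d\ge2$. We prove that, for every $\hbar>0$, the sum of the negative eigenvalues differs from its Weyl term by at most $C_d\hbar^{2-d}\|\nabla V_-^{d/4}\|_{L^2}^2$. No further smoothness and no non-critical condition are assumed. For $d\ge3$, and on average over the energy, one derivative in $L^2$ is also necessary for a remainder of this order. We then show, in all dimensions, that the least kinetic energy of fermions with density $\rho$ equals the Thomas--Fermi energy up to $C_d\int|\nabla\sqrt\rho|^2$. Apart from the value of $C_d$, the upper bound is the March--Young inequality for mixed states. The lower bound is a Lieb--Thirring inequality with the exact semiclassical constant and a gradient error.
\end{abstract}

\tableofcontents

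\section{Introduction}

The subject of this paper is the operator $H_\hbar=-\hbar^2\Delta+V$ in $L^2(\R^d)$, defined by its quadratic form, when $V$ has little regularity. Write $t_-=\max(0,-t)$. We study the Riesz means $\Tr(H_\hbar)_-^\gamma$ for $0\le\gamma\le1$, where $\gamma=0$ stands for the counting function. Our main concern is $\gamma=1$, which gives the ground state energy of non-interacting fermions.

For smooth potentials satisfying a non-critical condition, Helffer and Robert \cite{HR1,HR2} proved
\begin{equation}\label{HR}
\Big|\Tr(H_\hbar)_-^\gamma-L_\gamma\hbar^{-d}\int V_-^{\gamma+d/2}\Big|\le C\hbar^{1+\gamma-d},
\qquad L_\gamma=\int_{|p|<1}(1-p^2)^\gamma\frac{dp}{(2\pi)^d}.
\end{equation}
Mikkelsen \cite{M1} obtained estimates of this order for elliptic operators with non-smooth coefficients. For $\gamma=1$ he assumes a non-critical condition and coefficients in $C^{2,\mu}$ with $\mu>0$. This leaves two questions.
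\begin{enumerate}
\item How much regularity does the optimal remainder really require?
\item Which property of $V$ does the constant in \eqref{HR} measure?
\end{enumerate}
For $\gamma=1$, the term of order $\hbar^{2-d}$ in the formal gradient expansion is a multiple of $\int|\nabla V_-^{d/4}|^2$. We will show that this quantity controls the entire remainder.

\subsection{Assumptions and main results I}

\begin{assumption}\label{ass}
The function $V\in L^1_{\rm loc}(\R^d)$ is real and $V_-^{d/4}\in H^1(\R^d)$.
\end{assumption}

The Gagliardo--Nirenberg inequality then gives $V_-\in L^{1+d/2}$, so $H_\hbar$ is bounded below.

\begin{thm}\label{main1}
Let $d\ge2$. There is a constant $C_d$ such that, for every $V$ satisfying Assumption~\ref{ass} and every $\hbar>0$,
\begin{equation}\label{sum}
\Big|\Tr(H_\hbar)_--L_1\hbar^{-d}\int V_-^{1+d/2}\Big|\le C_d\,\hbar^{2-d}\int|\nabla V_-^{d/4}|^2 .
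\end{equation}
Moreover, the densities $\rho_\hbar(x)=\hbar^d\one(H_\hbar<0)(x,x)$ and $\sigma=L_0V_-^{d/2}$ satisfy
\begin{equation}\label{dens}
\int(\rho_\hbar-\sigma)^2(\rho_\hbar+\sigma)^{2/d-1}\le C_d\,\hbar^2\int|\nabla V_-^{d/4}|^2 .
\end{equation}
\end{thm}

The potential need not be bounded or continuous, and $V_+$ does not enter the estimate. The lower Riesz means follow.

\begin{corollary}\label{riesz}
Let $d\ge3$ and $\nu>0$. Suppose that $V-\mu$ satisfies Assumption~\ref{ass} for all $\mu\le\nu$, and that $\sup_{\mu\le\nu}\|\nabla(V-\mu)_-^{d/4}\|_{L^2}<\infty$. Then \eqref{HR} holds for all $\gamma\in[0,1]$ and $0<\hbar\le\nu/2$.
\end{corollary}

\begin{example}
Let $V\in H^1_{\rm loc}$ be bounded below, with $\{V<2\nu\}$ bounded. If $d\ge4$, Corollary~\ref{riesz} applies with no further condition. If $d=3$, it applies when $\Delta V\in L^1_{\rm loc}$, because
\[
\int_{V<\mu}|\nabla V|^2(\mu-V)^{-1/2}=2\int(V-\mu)_-^{1/2}\Delta V .
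\]
If $d=2$, Assumption~\ref{ass} is more restrictive. It allows $V=-u^2$ for every real $u\in H^1$, but it fails when $V$ crosses zero transversally.
\end{example}

The next theorem shows that neither the power of $\hbar$ nor the regularity in \eqref{sum} can be improved.

\begin{thm}\label{converse}
Let $d\ge3$, and let $V\in L^\infty_{\rm loc}(\R^d)$ be bounded below with $e^{-V}\in L^1$. Put
\[
I_\hbar=\hbar^{d-2}\int_\R\Big|\Tr(H_\hbar-\mu)_--L_1\hbar^{-d}\int(V-\mu)_-^{1+d/2}\Big|\,e^{-\mu}\,d\mu .
\]
Then
\[
c_d\|\nabla e^{-V/2}\|_{L^2}^2\le\liminf_{\hbar\to0}I_\hbar\le\sup_{\hbar>0}I_\hbar\le C_d\|\nabla e^{-V/2}\|_{L^2}^2 ,
\]
where the norm is $+\infty$ if $e^{-V/2}\notin H^1$.
\end{thm}

\subsection{Assumptions and main results II}

A \emph{state} is an operator $0\le\omega\le1$ on $L^2(\R^d)$ with $\Tr(1-\Delta)\omega<\infty$. Its density is $\rho_\omega(x)=\omega(x,x)$. For $\rho\ge0$ with $\sqrt\rho\in H^1$, the kinetic energy functional and the Weizs\"acker functional are
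\[
T(\rho)=\inf\{\Tr(-\Delta)\omega:\ \rho_\omega=\rho\},\qquad \cW(\rho)=\int|\nabla\sqrt\rho|^2 .
\]
The Thomas--Fermi constant is $\ctf=\frac d{d+2}L_0^{-2/d}$.

\begin{thm}\label{main2}
Let $d\ge1$. There is a constant $C_d$ such that, for every $\rho\ge0$ with $\sqrt\rho\in H^1(\R^d)$,
\[
\ctf\int\rho^{1+2/d}-C_d\,\cW(\rho)\ \le\ T(\rho)\ \le\ \ctf\int\rho^{1+2/d}+C_d\,\cW(\rho).
\]
\end{thm}

\begin{remark}
We do not determine the best constants. The Lieb--Thirring conjecture \cite{LT} says that the lower bound holds with $C_d=0$ for $d\ge3$, and March and Young \cite{MY} proposed the upper bound with $C_d=1$. Neither value is obtained here. The infimum defining $T$ runs over all $0\le\omega\le1$, and we make no claim about an upper bound with Slater determinants.
\end{remark}

\subsection{Previous work}

Optimal remainders for non-smooth coefficients are due to Zielinski \cite{Z}, Ivrii \cite{I}, Bronstein and Ivrii \cite{BI} and Mikkelsen \cite{M1}. They treat more general operators than we do, by placing the operator between two mollified ones. For Schr\"odinger operators on $\R^d$, Mikkelsen \cite{M2} removed the non-critical condition. His theorem for $\gamma=1$ requires $d\ge4$ and $V\in C^{2,1}$ on a neighbourhood of the classically allowed region, and he notes that one would like an assumption on $V_-$ alone. The leading term under minimal assumptions is in Frank \cite{F}.

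The argument of March and Young is valid for $d=1$; see Lieb \cite{L} for the problem in higher dimensions. The closest earlier results to Theorem~\ref{main2} that we know of take the form
\[
\Big|T(\rho)-\ctf\int\rho^{1+2/d}\Big|\le\varepsilon\int\rho^{1+2/d}+\frac C\varepsilon\,\cW(\rho),\qquad 0<\varepsilon<1 .
\]
The upper bound is due to Lewin, Lieb and Seiringer \cite{LLS}. The lower bound is due to Nam \cite{N}, with a larger power of $1/\varepsilon$, and to Seiringer and Solovej \cite{SS}. For the densities $N\rho$ with $N\to\infty$, these give an error $O(N^{1+1/d})$. Theorem~\ref{main2} gives $O(N)$.

Several ideas in our proof come from earlier work. Section~\ref{s3} starts from a localised form of the trace identity of Harrell and Stubbe \cite{HS,S}. Localisation to level sets of the density is used in \cite{LLS,SS}. Theorem~\ref{stab} is a version, for a variable background, of the positive density Lieb--Thirring inequality of Frank, Lewin, Lieb and Seiringer \cite{FLLS}. Adjusting a density by a change of variables goes back to \cite{MY}.

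The main new step is as follows. The trace identity bounds the error in the energy by an integral that is linear in the quantum density. Convexity bounds the error in the density by errors in the energy. For band-limited potentials these two estimates close on each other (Section~\ref{s4}). High frequencies of the potential are treated in Section~\ref{s5}, and those of the density in Section~\ref{s6}.

\section{Preliminaries and notation}

\subsection{Notation and definitions}

Unless indicated otherwise, constants depend only on $d$. We set $\hbar=1$ and $p=-i\nabla$, and write
\[
e^\cl(U)=L_1U^{1+d/2},\qquad \rho^\cl(U)=L_0U^{d/2},\qquad \fm(t)=\min(|t|,t^2).
\]
We have $L_0=(1+\frac d2)L_1$ and $L_1=(1+\frac d4)L_2$. Thus $\rho^\cl$ is the derivative of $e^\cl$, and
\begin{equation}\label{leg}
U\rho-e^\cl(U)\le\ctf\rho^{1+2/d},\quad\text{with equality if }\rho=\rho^\cl(U).
\end{equation}

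A state can be written as $\omega=\sum_i|v_i\rangle\langle v_i|$ with $v=(v_i)\in H^1(\R^d;\ell^2)$. Then $\rho_\omega=|v|^2$. Put $n=v/|v|$ where $v\neq0$. If $r\in H^1$ and $0\le r\le|v|$, the state $\omega^{[r]}=(r/|v|)\,\omega\,(r/|v|)$ has density $r^2$. Since $|n|=1$,
\begin{equation}\label{polar}
\Tr(-\Delta)\omega^{[r]}=\int\big(|\nabla r|^2+r^2|\nabla n|^2\big).
\end{equation}
We will also use the Lieb--Thirring inequality \cite{LT}, which states that $\Tr(-\Delta)\omega\ge c_{\rm LT}\int\rho_\omega^{1+2/d}$ with $c_{\rm LT}>0$.

\subsection{Periodic operators}

Periodic means periodic under $\ell\mathbb Z^d$ for some $\ell>0$. \emph{No constant will depend on $\ell$.} Integrals and $L^2$ norms $\|\cdot\|$ of periodic functions are taken over one cell $\mathcal C$. For operators commuting with the lattice translations, $\tau$ is the trace per cell and $\|A\|_\tau^2=\tau(A^*A)$. A periodic state is such an operator with $0\le\omega\le1$ and $\tau((1-\Delta)\omega)<\infty$.

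Let $W$ be real, Lipschitz and periodic, and let $H_W=-\Delta-W$. Its Bloch fibres $H_W(k)$ have discrete spectrum. The symbol $\sum_a$ denotes the sum over an orthonormal basis $u_a$ of quasi-periodic eigenfunctions, followed by the average over $k$. We use the letter $a$ also for the eigenvalue. In double sums both indices belong to the same fibre, and $A_{ba}=\langle u_b,Au_a\rangle$. Put $P_W=\one(H_W<0)$ and
\begin{gather*}
\rho_W=\sum_{a<0}|u_a|^2,\qquad e_W=\sum_aa_-|u_a|^2,\qquad e^{(2)}_W=\sum_aa_-^2|u_a|^2,\\
(\Sigma_W)_{ij}=\re\sum_{a<0}\overline{\partial_iu_a}\,\partial_ju_a .
\end{gather*}
The energy $E(W)=\int e_W$ is the maximum of $-\tau(H_W\omega)$ over periodic states. Hence
\begin{equation}\label{convex}
E(W')\ge E(W)+\int\rho_W(W'-W).
\end{equation}

\begin{lemma}\label{apriori}
Suppose that $0\le W\le\lambda$.
\begin{enumerate}
\item[(i)] We have $\rho_W\le C\lambda^{d/2}$. Moreover $\mu^{-2-d/2}e^{(2)}_{W+\mu}\to L_2$ pointwise and boundedly as $\mu\to\infty$.
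\item[(ii)] In the sense of distributions,
\begin{equation}\label{stress}
\tr\Sigma_W=W\rho_W-e_W+\tfrac12\Delta\rho_W,\qquad
\dv\Sigma_W=\tfrac12\rho_W\nabla W+\tfrac14\nabla\Delta\rho_W .
\end{equation}
If $\lambda\le4$, then $|\Sigma_W|+|\Delta\rho_W|\le C$.
\item[(iii)] Uniformly for $\frac12\le W\le2$, we have $\|\rho_W-\rho^\cl(W)\|_\infty\to0$ as $\|\nabla W\|_\infty\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $b_s$ the Brownian bridge associated with $\Delta$, the Feynman--Kac formula reads
\begin{equation}\label{FK}
e^{-tH_W}(x,x)=(4\pi t)^{-d/2}\,\mathbb E\exp\Big(t\int_0^1W(x+\sqrt t\,b_s)\,ds\Big).
\end{equation}
Taking $t=1/\lambda$ bounds $\rho_W$. Letting $t\to0$ and using Karamata's theorem gives the rest of (i).

For (iii), suppose that $\|\nabla W_n\|_\infty\to0$ and $W_n(x_n)\to u$. By \eqref{FK}, the Laplace transforms of the spectral measures at $x_n$ converge to that of $-\Delta-u$. The limiting measure has no atoms, so $\rho_{W_n}(x_n)\to\rho^\cl(u)$.

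The identities \eqref{stress} follow term by term from $\Delta u_a=-(W+a)u_a$. If $\lambda\le4$ and $\phi$ is a unit vector in the range of $P_W$, then (i) bounds $\phi$ and $H_W\phi$ in $L^\infty$. Hence $\Delta\phi$ and $\nabla\phi$ are bounded. Since $(\Sigma_W)_{jj}(x)=\sup_\phi|\partial_j\phi(x)|^2$, this proves (ii).
\end{proof}

If $W$ is a trigonometric polynomial, then $H_W$ has no eigenvalues by Thomas' theorem \cite{T}; see \cite[Section XIII.16]{RS}. So zero is an eigenvalue of $H_W(k)$ only for a null set of $k$. In particular, $W\mapsto\rho_W\in L^1(\mathcal C)$ is continuous on every finite-dimensional space of real trigonometric polynomials.

\subsection{Approximation of potentials and densities}\label{levels}

Let $\cB_\kappa$ be the space of real periodic functions whose frequencies satisfy $|q|\le\kappa$. Fix an even Schwartz function $k>0$ on $\R$ with $\int k=1$ and $\supp\hat k\subset[-1/d,1/d]$. Let $K_\kappa$ be convolution with $\prod_j\kappa k(\kappa x_j)$. It maps into $\cB_\kappa$, and
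\begin{equation}\label{moll}
\|f-K_\kappa f\|\le C_\kappa\|\nabla f\|,\qquad
\Big|\int f_1(f_2-K_\kappa f_2)\Big|\le C_\kappa\|\nabla f_1\|\|\nabla f_2\| .
\end{equation}
For a periodic state $\omega$, let $K_\kappa\omega$ be the average of its translates with the same kernel. This is a periodic state with density $K_\kappa\rho_\omega$ and with the same kinetic energy as $\omega$. We also fix a real even $\psi\in C_c^\infty(B(0,2))$ equal to one on the unit ball, and put $G_\kappa=\psi(p/\kappa)$. This operator is bounded on $L^2$ and $L^\infty$ uniformly in $\kappa$.

Next we decompose a density $0\le\sigma\in C_c^\infty(\R^d)$ according to its size. Let $\beta>0$ be a small constant, to be fixed in Section~\ref{s7}, and put $t=\beta^{-1}\log(\sigma/L_0)$. Choose a smooth $\Upsilon:\R\to[-2,2]$ that is the identity on $[-1,1]$ and locally constant outside $[-2,2]$. For $j\in\mathbb Z$ define
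\[
\theta_j=\one(|t-j|\le1)\cos\tfrac\pi2(t-j),\qquad
\theta_j'=(1-\theta_j^2)^{1/2},\qquad
\sigma_j=L_0e^{\beta j+\beta\Upsilon(t-j)} .
\]
On $\{\sigma>0\}$ we have $\sum\theta_j^2=1$ and $\sum\theta_j^4\ge\frac12$. The function $\sigma_j$ is smooth, constant outside $\supp\sigma$, and equal to $\sigma$ on $\supp\theta_j$. Moreover
\begin{equation}\label{Dj}
D_j:=\cW(\sigma_j)+e^{\beta j}\int\big(|\nabla\theta_j|^2+|\nabla\theta_j'|^2\big)
\quad\text{satisfies}\quad \sum_jD_j\le C_\beta\cW(\sigma).
\end{equation}

The dilation $\sigma\mapsto\lambda^d\sigma(\lambda\,\cdot)$ with $\lambda^d=e^{-\beta j}$ turns the piece with index $j$ into the piece with index $0$. It multiplies kinetic energies, $\int\theta_j^2\sigma^{1+2/d}$ and $D_j$ by the same factor $\lambda^2$. It will therefore suffice to estimate the piece $j=0$. To do so we choose a cell containing $\supp\sigma$ in its interior and extend $\sigma_0$ periodically.

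\section{Sum rules and a local Weyl law}\label{s3}

The remainder will be expressed through the quantity
\[
\cS(W)=\sum_{j=1}^d\ \sum_{a<0\le b}(b-a)|(p_j)_{ba}|^2 .
\]
All weights $w$ and $\varphi$ below are real, Lipschitz and periodic.

\begin{lemma}\label{sumrules}
We have
\begin{equation}\label{sr}
\sum_{a<0\le b}(b-a)|w_{ba}|^2=\int|\nabla w|^2\rho_W,\qquad
\cS(W)=\frac12\int\nabla W\cdot\nabla\rho_W ,
\end{equation}
and
\begin{equation}\label{grade}
\|\nabla e_W\|\le2\|\rho_W\|_\infty\|\nabla W\| .
\end{equation}
\end{lemma}

\begin{proof}
In both sums we may include the terms with $b<0$, since they cancel in pairs. Now
\[
\langle wu_a,(H_W-a)wu_a\rangle=\int|\nabla w|^2|u_a|^2,\qquad (H_W-a)\partial_ju_a=(\partial_jW)u_a .
\]
This gives \eqref{sr}, and also
\begin{equation}\label{comm}
(b-a)(\partial_j)_{ba}=(\partial_jW)_{ba}.
\end{equation}
For bounded real periodic $f$ we have $\int f\partial_je_W=\sum_{a,b}(a_--b_-)f_{ab}(\partial_j)_{ba}$. Only terms with $\min(a,b)<0$ contribute. By \eqref{comm} and the Cauchy--Schwarz inequality, the sum is at most $2\|fP_W\|_\tau\|(\partial_jW)P_W\|_\tau$. This proves \eqref{grade}.
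\end{proof}

The classical counterpart of
\[
r_W=We_W-\big(1+\tfrac d4\big)e_W^{(2)}
\]
vanishes. The next lemma estimates $r_W$ itself.

\begin{lemma}\label{virial}
If $0\le W\le\lambda$ and $|w|\le1$, then
\[
\Big|\int w\,r_W\Big|\le C\big(\lambda^{1+d/2}\|\nabla w\|^2+\lambda^{d/2-1}\|\nabla W\|^2+\cS(W)\big).
\]
\end{lemma}

\begin{proof}
Write $H=H_W$, $P=P_W$ and $F(t)=t_-^2$. Realise the fibres as $H(k)=(p+k)^2-W$ on the torus. The function $k\mapsto\Tr\big(w(p_j+k_j)F(H(k))\big)$ is periodic. It is also $C^1$: locally in $k$, the spectral subspace below a suitable positive level is finite-dimensional and analytic, and $F$ is $C^1$. Its derivative in $k_j$ therefore has mean zero.

The matrix elements of $\partial_{k_j}F(H(k))$ are $2\frac{F(a)-F(b)}{a-b}(p_j)_{ab}$, with the quotient read as $F'(a)$ if $a=b$. Thus this derivative equals $p_jF'(H)+F'(H)p_j+B_j$. Here $B_j$ is self-adjoint, its diagonal blocks with respect to $P$ vanish, and
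\[
(B_j)_{ab}=\frac{2|a|b}{|a|+b}(p_j)_{ab}\qquad(a<0\le b).
\]
We sum over $j$ and use $|\nabla u_a|^2=(a+W)|u_a|^2+\frac12\Delta|u_a|^2$. The result is
\[
0=d\int we^{(2)}_W+4\int w\big(e^{(2)}_W-We_W\big)+\int\nabla w\cdot\nabla e_W+\sum_j\tau(wp_jB_j),
\]
that is,
\begin{equation}\label{ident}
4\int w\,r_W=\int\nabla w\cdot\nabla e_W+\sum_j\tau(wp_jB_j).
\end{equation}
By \eqref{grade}, the first term is at most $C\lambda^{d/2}\|\nabla w\|\|\nabla W\|$ in modulus. For the second, put
\[
\mathcal D(A)=\sum_{a<0\le b}\min(|a|,b)|A_{ba}|^2=\int_0^\infty\|\one(H>t)A\one(H<-t)\|_\tau^2\,dt .
\]
Then
\[
|\tau(wp_jB_j)|\le2\cS(W)^{1/2}\big(\mathcal D(wp_j)^{1/2}+\mathcal D(p_jw)^{1/2}\big).
\]
Insert $P+P^\perp$ between $w$ and $p_j$. Since $\|p_jP\|^2\le\lambda$, \eqref{sr} gives
\begin{align*}
\mathcal D(wp_j)&\le2\lambda\int_0^\infty\|\one(H>t)wP\|_\tau^2\,dt+2\int_0^\infty\|P^\perp p_j\one(H<-t)\|_\tau^2\,dt\\
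&\le2\lambda\int|\nabla w|^2\rho_W+2\cS(W).
\end{align*}
Finally $p_jw=wp_j-i\partial_jw$, and $\mathcal D(\partial_jw)\le\lambda\int|\nabla w|^2\rho_W$ because $H\ge-\lambda$. Lemma~\ref{apriori}(i) completes the proof.
\end{proof}

\begin{thm}\label{local}
If $\frac14\le W\le4$ and $|\varphi|\le1$, then
\[
\Big|\int\varphi\,\big(e_W-e^\cl(W)\big)\Big|\le C\big(\|\nabla\varphi\|^2+\|\nabla W\|^2+\cS(W)\big).
\]
\end{thm}

\begin{proof}
Since $\partial_\mu e^{(2)}_{W+\mu}=2e_{W+\mu}$, we have
\[
\partial_\mu\big[(W+\mu)^{-2-d/2}e^{(2)}_{W+\mu}\big]=2(W+\mu)^{-3-d/2}r_{W+\mu}.
\]
We integrate over $\mu>0$ and use Lemma~\ref{apriori}(i). This gives
\[
\int\varphi\big(e_W-e^\cl(W)\big)=\int\frac\varphi W\,r_W-\Big(2+\frac d2\Big)\int_0^\infty(1+\mu)^{-3-d/2}\Big(\int w_\mu r_{W+\mu}\Big)d\mu ,
\]
where $w_\mu=\varphi W^{1+d/2}\big(\frac{1+\mu}{W+\mu}\big)^{3+d/2}$. The weights $\varphi/W$ and $w_\mu$ are bounded by $C$, and their gradients by $C(|\nabla\varphi|+|\nabla W|)$.

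Apply Lemma~\ref{virial} with $\lambda=4+\mu$. The gradient terms are integrable in $\mu$. For the remaining term, \eqref{comm} and Lemma~\ref{apriori}(i) give
\begin{align*}
\int_0^\infty\frac{\cS(W+\mu)}{(1+\mu)^{3+d/2}}\,d\mu
&=\sum_j\sum_{a<b}\frac{|(\partial_jW)_{ba}|^2}{b-a}\int_{a_+}^{b_+}\frac{d\mu}{(1+\mu)^{3+d/2}}\\
&\le\int|\nabla W|^2\sum_a\frac{|u_a|^2}{(1+a_+)^{3+d/2}}\le C\|\nabla W\|^2 .\qedhere
\end{align*}
\end{proof}

\section{Weyl law for band-limited potentials}\label{s4}

We now remove $\cS$ from Theorem~\ref{local}. Given a periodic potential $U$, write $D=\|\nabla U\|^2$. The excess energy of a periodic state $\omega$ is
\[
\cE(\omega)=\tau(H_U\omega)+E(U)\ge0 .
\]

\begin{thm}\label{band}
There is $\kappa_0\in(0,1]$, depending only on $d$, with the following property. Let $U\in\cB_{\kappa_0}$ satisfy $\frac12\le U\le2$, and let $\Pi$ be the orthogonal projection onto $\cB_{\kappa_0}$. Then:
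\begin{enumerate}
\item[(i)] $\big|\int\varphi(e_U-e^\cl(U))\big|\le C(D+\|\nabla\varphi\|^2)$ whenever $|\varphi|\le1$.
\item[(ii)] $\|\Pi(\rho_U-\rho^\cl(U))\|^2+\|\nabla\Pi\rho_U\|^2\le CD$.
\item[(iii)] $\big|\int g(\rho_\omega-\rho_U)\big|\le C(\cE(\omega)+D+\|g\|^2)$ for all periodic states $\omega$ and all $g\in\cB_{\kappa_0}$ with $|g|\le1$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $0<\kappa\le1$ and $U\in\cB_\kappa$ with $\frac12\le U\le2$. The constants in this proof do not depend on $\kappa$. Let $\Psi(t)$ be the point of $[-\frac14,\frac14]$ nearest to $t$, so that $|t-\Psi(t)|\le t^2$. Put $R(W)=E(W)-\int e^\cl(W)$. Fix $\varepsilon>0$, and for $g\in\cB_\kappa$ define
\[
W_g=U+\Psi(g),\qquad N(g)=\varepsilon+D+\|g\|^2,\qquad
\Lambda=\sup_{g\in\cB_\kappa}\frac{|R(W_g)|}{N(g)} .
\]
Since $|R(W_g)|\le C\ell^d$, the number $\Lambda$ is finite. Also $\|\nabla W_g\|^2\le2N(g)$.

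Let $g,v\in\cB_\kappa$, $W=W_g$ and $W'=W_{g+v}$. By \eqref{convex}, Taylor's formula for $e^\cl$ and $|W'-W|\le|v|$,
\[
\int\big(\rho_W-\rho^\cl(W)\big)(W'-W)\le R(W')-R(W)+C\|v\|^2 .
\]
The densities are bounded and $|W'-W-v|\le g^2+(g+v)^2$. Hence
\begin{equation}\label{dual}
\int\big(\rho_W-\rho^\cl(W)\big)v\le C(1+\Lambda)\big(N(g)+\|v\|^2\big).
\end{equation}

Choose $v=-\kappa^{-1}\Delta(U+g)$. It lies in $\cB_\kappa$, and $\|v\|^2\le\|\nabla(U+g)\|^2\le2N(g)$. Recall that $|\Delta\rho_W|\le C$ and $|W-U-g|\le g^2$. By \eqref{sr} and \eqref{dual},
\begin{align*}
2\cS(W)=-\int W\Delta\rho_W&\le\kappa\int\rho_Wv+C\|g\|^2\\
&=\kappa\int\big(\rho_W-\rho^\cl(W)\big)v+\int\nabla\rho^\cl(W)\cdot\nabla(U+g)+C\|g\|^2\\
&\le C(1+\kappa\Lambda)N(g).
\end{align*}
Theorem~\ref{local} with $\varphi=1$ now yields $\Lambda\le C_0(1+\kappa\Lambda)$ for some $C_0\ge1$. Take $\kappa=\kappa_0=1/(2C_0)$. Then $\Lambda\le2C_0$, and we may let $\varepsilon\to0$.

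With $g=0$ we get $\cS(U)\le CD$, so (i) follows from Theorem~\ref{local}. For the first term in (ii), use \eqref{dual} with $g=0$ and with $v$ a small multiple of $\Pi(\rho_U-\rho^\cl(U))$. The second term is then controlled because $\kappa_0\le1$ and $\|\nabla\rho^\cl(U)\|^2\le CD$.

In (iii) we may assume $|g|\le\frac14$. The inequality $\tau(H_{U+g}\omega)\ge-E(U+g)$ gives
\[
\int g(\rho_\omega-\rho_U)\le\cE(\omega)+E(U+g)-E(U)-\int g\rho_U .
\]
By the bound on $\Lambda$ and by (ii), the last three terms add up to at most $C(D+\|g\|^2)$. The same applies to $-g$.
\end{proof}

\section{Stability of the density}\label{s5}

In this section $d\ge2$ and $U$ is as in Theorem~\ref{band}. We write $H=H_U$ and $P=P_U$. We will remove the restriction on the frequencies of $g$ in Theorem~\ref{band}(iii). This is where the dimension matters: the corresponding inequality for constant $U$ is false when $d=1$, see \cite{FLLS}.

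\begin{thm}\label{stab}
For every periodic state $\omega$,
\[
\int\fm(\rho_\omega-\rho_U)\le C(\cE(\omega)+D).
\]
Moreover $\|\rho_U-\rho^\cl(U)\|^2\le CD$.
\end{thm}

All derivatives of $U$ are bounded. Hence, for $r\ge1$, we have the elliptic estimate
\begin{equation}\label{ell}
\|\phi\|_{H^{n+2}(B(y,r))}\le C_n\big(\|\phi\|_{L^2(B(y,2r))}+\|H\phi\|_{H^n(B(y,2r))}\big).
\end{equation}
If $\phi\in L^2(\R^d)$ lies in the range of $\one(|H|\le s)$ and $s\le4$, then also
\begin{equation}\label{Hphi}
\|H\phi\|_{H^n(\R^d)}\le C_n\|H\phi\|_{L^2(\R^d)}\le C_ns\|\phi\|_{L^2(\R^d)} .
\end{equation}
In the next two lemmas, $g$ is real and periodic, $|g|\le1$, and $g$ has no frequencies in $|q|\le\kappa_0/2$. We put
\[
m=|g|+|\nabla U|,\qquad N=D+\|g\|^2 .
\]

\begin{lemma}\label{LTlem}
There is a constant $C_1$ such that $\tau(mA)\le C_1(\tau(|H|A)+N)$ for every periodic $A$ with $0\le A\le P$ or $0\le A\le P^\perp$.
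\end{lemma}

\begin{proof}
Let $\tilde m=K_{\kappa_0}m$. As the kernel of $K_{\kappa_0}$ is strictly positive, $m*\one_{B(0,2)}\le C\tilde m$. For $\phi$ in the range of $\one(|H|\le1)$, the Sobolev inequality, \eqref{ell} with $r=1$, and \eqref{Hphi} give
\[
\int_{\R^d}m|\phi|^2\le C\langle\phi,(\tilde m+|H|)\phi\rangle .
\]
On the complementary subspace, $m$ and $\tilde m$ are bounded by $C|H|$ as forms. Splitting an arbitrary vector into these two parts gives $m\le C(\tilde m+|H|)$.

We may assume that $\tau(|H|A)<\infty$. Then $P-A$ in the first case, and $P+A$ in the second, is a periodic state with excess energy $\tau(|H|A)$. Theorem~\ref{band}(iii), applied to a multiple of $\tilde m$, bounds $\tau(\tilde mA)$ as required.
\end{proof}

\begin{lemma}\label{HSlem}
Let $0<s\le4$. Let $Z$ be a periodic orthogonal projection with $Z\le\one(|H|\le s)$ and $ZmZ\le C_2s$. Then, with $C$ depending on $d$ and $C_2$,
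\[
\|ZgZ\|_\tau^2\le Cs^{1+1/(2d+10)}N .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: vectors in the range of $Z$ are spread out.}
Let $\phi\in L^2(\R^d)$ be a unit vector in this range. In this step, integrals are over $\R^d$. Put $f=(r^2+|x-y|^2)^{1/2}$ and $\eta=r^2f^{-3}$, where $r\ge1$. Then $\nabla^2f\ge\eta$ and $|\Delta^2f|+|\Delta\eta|\le Cr^{-2}\eta$. The Morawetz identity reads
\[
2\re\langle H\phi,(2\nabla f\cdot\nabla+\Delta f)\phi\rangle
=\int\Big(4\nabla^2f(\nabla\phi,\nabla\bar\phi)+(2\nabla f\cdot\nabla U-\Delta^2f)|\phi|^2\Big).
\]
Since $\int|\nabla U||\phi|^2\le C_2s$, it gives $\int\eta|\nabla\phi|^2\le Cs+Cr^{-2}\int\eta|\phi|^2$. On the other hand,
\[
\int\eta U|\phi|^2=\int\eta|\nabla\phi|^2-\frac12\int\Delta\eta\,|\phi|^2-\re\int\eta\bar\phi H\phi .
\]
As $U\ge\frac12$, we get $\int\eta|\phi|^2\le Cs$ for all $r\ge r_0$, where $r_0$ depends only on $d$. Thus
\begin{equation}\label{spread}
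\|\phi\|_{L^2(B(y,2r))}^2\le Csr\qquad(r\ge r_0).
\end{equation}
With \eqref{ell} and \eqref{Hphi} this also gives $Z(x,x)=\sup_\phi|\phi(x)|^2\le Cs$.

Now fix $r=s^{-1/(d+5)}$. If $r<r_0$, the lemma follows from $\|gZ\|_\tau^2\le Cs\|g\|^2$. So assume $r\ge r_0$. Choose a real $\chi\in C_c^\infty(B(0,1))$ with $\int\chi^2=1$, and put $\chi_y=r^{-d/2}\chi((\cdot-y)/r)$. Call $y$ \emph{good} if $|\partial^\alpha U|\le r^{-2}$ on $B(y,r)$ for $1\le|\alpha|\le2d$, and \emph{bad} otherwise. Then $g=g_{\rm good}+g_{\rm bad}$, where $g_{\rm good}=g\int_{\rm good}\chi_y^2\,dy$.

\emph{Step 2: bad points.}
By the Sobolev inequality, a bad $y$ satisfies $\|\nabla U\|^2_{H^{3d}(B(y,2r))}\ge cr^{-4}$. Since $U$ is band-limited, the bad points in a cell have measure at most $Cr^{d+4}D$. Hence $\int|g_{\rm bad}|\le Cr^{d+4}D$. Using $|g_{\rm bad}|\le m$, we obtain
\[
\|Zg_{\rm bad}Z\|_\tau^2\le\|ZmZ\|\int|g_{\rm bad}(x)|Z(x,x)\,dx\le Cs^2r^{d+4}D=Csr^{-1}D .
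\]

\emph{Step 3: good points.}
For good $y$ put
\[
a_y(p)=(1+p^2)^d\big(1+ir(p^2-U(y))\big),\qquad Y_y=a_y(p)\chi_yZ .
\]
We have $(p^2-U(y))\chi_y\phi=\chi_yH\phi+[p^2,\chi_y]\phi+(U-U(y))\chi_y\phi$. So \eqref{ell} gives, for $\phi$ in the range of $Z$,
\[
\|Y_y\phi\|_{L^2(\R^d)}^2\le Cr^{-d}\big(\|\phi\|^2_{L^2(B(y,2r))}+r^2\|H\phi\|^2_{H^{2d}(B(y,2r))}\big).
\]
By \eqref{Hphi}, \eqref{spread} and $rs\le1$, it follows that
\begin{equation}\label{Y}
\|Y_y\|^2\le Csr^{1-d},\qquad \int_{\rm good}Y_y^*Y_y\,dy\le C .
\end{equation}

Let $\tilde\chi\in C_c^\infty$ equal one on the unit ball, and let $g_y=g\,\tilde\chi((\cdot-y)/r)$. With $A_y=\bar a_y(p)^{-1}g_ya_y(p)^{-1}$ we have $Zg_{\rm good}Z=\int_{\rm good}Y_y^*A_yY_y\,dy$. By the operator Cauchy--Schwarz inequality and \eqref{Y}, its square is at most $C\int_{\rm good}Y_y^*A_yA_y^*Y_y\,dy$. Taking the trace per cell gives
\begin{equation}\label{good}
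\|Zg_{\rm good}Z\|_\tau^2\le Csr^{1-d}\int_{\mathcal C}\|A_y\|_{\rm HS}^2\,dy .
\end{equation}
Here
\[
\|A_y\|_{\rm HS}^2=C\int|\hat g_y(q)|^2J_y(q)\,dq,\qquad J_y(q)=\int|a_y(p)a_y(p+q)|^{-2}dp\le C .
\]

We claim that $J_y(q)\le Cr^{-3/2}$ for $|q|\ge\kappa_0/4$. Rotate so that $q=|q|e_1$. Put $h(t)=(1+r^2t^2)^{-1}$, $t_1=p^2-U(y)$ and $t_2=(p+q)^2-U(y)$. Then
\[
h(t_1)h(t_2)\le Ch(2|q|p_1+q^2)\big(h(t_1)+h(t_2)\big).
\]
Integration in $p_2$ gives a factor $Cr^{-1/2}$, because $\sup_c\int h(p_2^2-c)\,dp_2\le Cr^{-1/2}$. Integration in $p_1$ then gives $C(r|q|)^{-1}$. The factor $(1+p^2)^{-2d}$ takes care of any remaining variables. This proves the claim.

Finally write $g=\sum c_{q'}e^{iq'\cdot x}$. Parseval's identity in $y$ gives
\[
\int_{\mathcal C}|\hat g_y(q)|^2dy=\ell^d\sum_{q'}|c_{q'}|^2r^{2d}\big|\hat{\tilde\chi}(r(q-q'))\big|^2 .
\]
The integral of this over all $q$ is $Cr^d\|g\|^2$. Since $|q'|>\kappa_0/2$, its integral over $|q|<\kappa_0/4$ is at most $Cr^{d-2}\|g\|^2$. Hence \eqref{good} is at most $Csr^{-1/2}\|g\|^2$, and the lemma follows.
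\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
Let $Q=\omega-P$ and $\cE=\cE(\omega)$. We first show that
\begin{equation}\label{allg}
|\tau(gQ)|\le C(\cE+D+\|g\|^2)\qquad\text{for all real periodic $g$ with }|g|\le1 .
\end{equation}
Theorem~\ref{band}(iii) applies to a multiple of $G_{\kappa_0/2}g$. We may therefore assume that $g$ is as in the two lemmas.

Put $Q_+=P^\perp QP^\perp$ and $Q_-=-PQP$. Both are admissible in Lemma~\ref{LTlem}, and $\cE=\tau(|H|(Q_++Q_-))$. From $\omega^2\le\omega$ we get $Q^2\le Q_++Q_-$. Thus
\begin{equation}\label{Q2}
\tau(|H|Q^2)\le\cE,\qquad \tau(mQ^2)\le C(\cE+N).
\end{equation}

For $s\in\{4,2,1,\frac12,\dots\}$ let $F_s^\pm=\one(s/2<\pm H\le s)$. Split $F_s^\pm=X_s^\pm+Y_s^\pm$, where $X_s^\pm$ is the spectral projection of $F_s^\pm mF_s^\pm$ on $(2C_1s,\infty)$. The projections $X^\pm=\sum_sX_s^\pm$ have finite trace per cell and satisfy $\tau(mX^\pm)\ge2C_1\tau(|H|X^\pm)$. By Lemma~\ref{LTlem}, $X=X^++X^-$ satisfies $\tau(mX)\le CN$. Together with \eqref{Q2} and $\|Q\|\le1$, this gives
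\[
|\tau(gQ)-\tau(X^\perp gX^\perp Q)|\le2\tau(mX)^{1/2}\tau(mQ^2)^{1/2}+\tau(mX)\le C(\cE+N).
\]

Let $Z_s=\sum_{s'\le s}(Y_{s'}^++Y_{s'}^-)$ and $F=\one(H>4)$. As $H\ge-2$ has no eigenvalues, $X^\perp=Z_4+F$. We have
\[
|\tau(FgFQ)|\le\tau(FQ_+)\le\cE,\qquad
|\tau(FgZ_4Q)|\le\|gZ_4\|_\tau\|QF\|_\tau\le C\|g\|\cE^{1/2}.
\]

It remains to treat $Z_4gZ_4$. Since $\tau(Z_s)\to0$ as $s\to0$, we may telescope, using
\[
Z_sgZ_s-Z_{s/2}gZ_{s/2}=(Z_s-Z_{s/2})gZ_s+Z_{s/2}g(Z_s-Z_{s/2}).
\]
By \eqref{Q2},
\[
|\tau(Z_4gZ_4Q)|\le2\sum_s\|Z_sgZ_s\|_\tau\|Q(Z_s-Z_{s/2})\|_\tau
\le C\cE^{1/2}\Big(\sum_ss^{-1}\|Z_sgZ_s\|_\tau^2\Big)^{1/2}.
\]
Now $\|m^{1/2}Z_s\|\le2\sum_{s'\le s}(2C_1s')^{1/2}\le Cs^{1/2}$. So Lemma~\ref{HSlem} applies, and the last sum is at most $CN$. This proves \eqref{allg}.

The first assertion follows on taking $g=c\operatorname{sgn}(\rho_\omega-\rho_U)\min(1,|\rho_\omega-\rho_U|)$ with $c$ small.

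For the second, put $K=K_{\kappa_0}$ and $\omega=KP$. By \eqref{moll} and Theorem~\ref{band}(ii),
\[
\cE(\omega)=\int U(\Pi\rho_U-K\Pi\rho_U)\le CD .
\]
As $\rho_U$ is bounded, the first assertion gives $\|\rho_U-K\rho_U\|^2\le CD$. Finally $\|K\rho_U-\rho^\cl(U)\|^2\le CD$, again by \eqref{moll} and Theorem~\ref{band}(ii).
\end{proof}

\section{States with prescribed density}\label{s6}

In this section $d\ge1$. We prove the local form of the upper bound in Theorem~\ref{main2}.

\begin{thm}\label{trial}
There is $\beta_0\in(0,L_0/2)$ with the following property. Let $\rho$ be smooth and periodic with $|\rho-L_0|\le\beta_0$. Let $0\le\theta\le1$ be Lipschitz and supported in the interior of one cell. Then there is a periodic state $\omega$ with $\rho_\omega=\rho$ and
\[
\Tr(-\Delta)\theta\omega\theta\le\ctf\int\theta^2\rho^{1+2/d}+C\big(\|\nabla\rho\|^2+\|\nabla\theta\|^2\big).
\]
\end{thm}

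We need two lemmas. The first produces the low frequencies of $\rho$, and the second the high ones.

\begin{lemma}\label{fixed}
There are $\beta_0\in(0,L_0/2)$ and $\kappa\in(0,\kappa_0/3]$, depending only on $d$, such that the following holds. For $\rho$ as above there is $U\in\cB_{2\kappa}$ with $\frac12\le U\le2$ and $\|\nabla U\|\le C\|\nabla\rho\|$, for which $\rho_U-\rho$ has no frequencies in $|q|\le\kappa$.
\end{lemma}

\begin{proof}
Let $b=2/(dL_0)$ and $0<\delta\le\frac12$. On the compact convex set $\{u\in\cB_{2\kappa}:|u|\le\delta\}$, consider the continuous map
\[
u\mapsto G_\kappa\big[u-b(\rho_{1+u}-\rho)\big]=G_\kappa\big[n(u)-bz_u+b(\rho-L_0)\big].
\]
Here $z_u=\rho_{1+u}-\rho^\cl(1+u)$ and $n(u)=u-b(\rho^\cl(1+u)-L_0)$. Note that $n(0)=0$ and $|n'(u)|\le C|u|$.

The image of $u$ is bounded by $C(\delta^2+\|z_u\|_\infty+\beta_0)$, with $C$ independent of $\kappa$. Since $|\nabla u|\le C\kappa$, Lemma~\ref{apriori}(iii) shows that $\|z_u\|_\infty\to0$ uniformly as $\kappa\to0$. Choose first $\delta$, and then $\kappa$ and $\beta_0$, sufficiently small. The map then preserves the set, and Brouwer's theorem gives a fixed point $u$.

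Put $U=1+u$. The assertion about frequencies holds because $G_\kappa=1$ on $|q|\le\kappa$. By Theorem~\ref{band}(ii),
\[
\|\nabla u\|\le C\delta\|\nabla u\|+C\kappa\|\Pi z_u\|+C\|\nabla\rho\|\le C(\delta+\kappa)\|\nabla u\|+C\|\nabla\rho\| .
\]
If $\delta$ and $\kappa$ were chosen small enough, the first term can be absorbed.
\end{proof}

For the rest of this section we fix this $\kappa$ and put $K=K_\kappa$.

\begin{lemma}\label{transport}
For $\rho$ as above there is a diffeomorphism $\Phi=\mathrm{id}+\xi$ of $\R^d$, with $\xi$ periodic, whose Jacobian $J$ satisfies $\rho=J\,(K\rho)\circ\Phi$, and such that
\[
\|\xi\|+\|\nabla\xi\|+\|J-1\|\le C\|\nabla\rho\| .
\]
\end{lemma}

\begin{proof}
We use a triangular map of Knothe--Rosenblatt type. Let $\rho_j$ be $\rho$ convolved with $\kappa k(\kappa\,\cdot)$ in each of the first $j$ variables. Thus $\rho_0=\rho$ and $\rho_d=K\rho$. We have $\rho_{j-1}-\rho_j=\partial_j\zeta_j$, where $\zeta_j$ is the convolution of $\rho_{j-1}$ in $x_j$ with $\one(t>0)-\int_{-\infty}^{\kappa t}k$. This function of $t$ is odd and rapidly decreasing, so
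\[
\|\zeta_j\|+\|\nabla\zeta_j\|\le C\|\nabla\rho\|,\qquad |\zeta_j|\le C .
\]
For $i<j$, the derivatives $\partial_i\zeta_j$ and $\partial_i\rho_j$ are bounded by $C$.

Define $\eta_j$ by
\[
\int_0^{\eta_j(x)}\rho_j(x+te_j)\,dt=\zeta_j(x),
\]
and put $\Phi_j=\mathrm{id}+\eta_je_j$. Then $|\eta_j|\le C|\zeta_j|$ and
\[
(\rho_j\circ\Phi_j)\,\nabla\eta_j=\nabla\zeta_j-\int_0^{\eta_j}\nabla\rho_j(\cdot+te_j)\,dt .
\]
Hence $\|\eta_j\|+\|\nabla\eta_j\|\le C\|\nabla\rho\|$, and $|\partial_i\eta_j|\le C$ for $i<j$. The $j$th component of the last display says that $(\rho_j\circ\Phi_j)(1+\partial_j\eta_j)=\rho_{j-1}$. So $\Phi_j$ is a diffeomorphism whose Jacobian is bounded above and below.

Let $\Phi=\Phi_d\circ\dots\circ\Phi_1$ and $\Phi_{<j}=\Phi_{j-1}\circ\dots\circ\Phi_1$. Then $\rho=J\,(K\rho)\circ\Phi$, $\xi_j=\eta_j\circ\Phi_{<j}$, and
\[
\nabla\xi_j=(\nabla\eta_j)\circ\Phi_{<j}+\sum_{i<j}\big((\partial_i\eta_j)\circ\Phi_{<j}\big)\nabla\xi_i .
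\]
The bounds on $\xi$ and $\nabla\xi$ follow by induction on $j$. Finally $|J-1|\le C(|\rho-K\rho|+|\xi|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trial}]
Let $\varphi$ be the periodic extension of $\theta^2$, and put $D_*=\|\nabla\rho\|^2+\|\nabla\theta\|^2$. Take $U$ from Lemma~\ref{fixed}. The state $\bar\omega=KP_U$ has density $\bar\rho=K\rho_U=K\rho$ and kinetic tensor $\bar\Sigma=K\Sigma_U$. All derivatives of $\bar\rho$ and $\bar\Sigma$ are bounded. By \eqref{stress},
\[
\tr\bar\Sigma=K(U\rho_U-e_U)+\tfrac12\Delta\bar\rho,\qquad
\dv\bar\Sigma=\tfrac12K(\rho_U\nabla U)+\tfrac14\nabla\Delta\bar\rho .
\]
Since $3\kappa\le\kappa_0$, we have $K(U\nabla\rho_U)=K(U\nabla\Pi\rho_U)$. So \eqref{grade} and Theorem~\ref{band}(ii) give
\begin{equation}\label{divS}
\|\nabla\tr\bar\Sigma\|^2+\|\dv\bar\Sigma\|^2\le CD_* .
\end{equation}

Define $\omega(x,y)=\sqrt{J(x)J(y)}\,\bar\omega(\Phi(x),\Phi(y))$. This operator is unitarily equivalent to $\bar\omega$ and has density $\rho$. In the notation of \eqref{polar}, its unit vector is $\bar n\circ\Phi$, where $\bar n$ belongs to $\bar\omega$. Also $\bar\rho\,|e\cdot\nabla\bar n|^2\le\bar\Sigma(e,e)$ for $e\in\R^d$. Therefore
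\begin{align*}
\Tr(-\Delta)\theta\omega\theta&\le\int|\nabla(\theta\sqrt\rho)|^2+\int\varphi J\sum_i(\bar\Sigma\circ\Phi)(\partial_i\Phi,\partial_i\Phi)\\
&=\int\varphi J\,(\tr\bar\Sigma)\circ\Phi+2\sum_{i,j}\int\varphi\,\bar\Sigma_{ij}\partial_i\xi_j+O(D_*).
\end{align*}
The terms put into the error are pointwise $O\big(|\nabla\xi|(|\nabla\xi|+|\xi|+|J-1|)\big)$. The sum over $i,j$ is also $O(D_*)$, by integration by parts and \eqref{divS}.

Put $f=\tr\bar\Sigma/\bar\rho$. Then $\|\nabla f\|^2\le CD_*$ and $f\circ\Phi=f+\xi\cdot\nabla f+O(|\xi|^2)$. Using \eqref{moll},
\begin{align*}
\int\varphi J\,(\tr\bar\Sigma)\circ\Phi=\int\varphi\rho\,f\circ\Phi
&=\int\varphi\bar\rho f+O(D_*)\\
&=\int(K\varphi)(U\rho_U-e_U)+O(D_*).
\end{align*}
By Theorem~\ref{band}(i) we may replace $e_U$ by $e^\cl(U)$. We may also replace $\rho_U$ by $\rho$. Indeed, $UK\varphi\in\cB_{\kappa_0}$ and $\rho_U-\rho$ has no frequencies in $|q|\le\kappa$, so
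\[
\Big|\int(UK\varphi)(\rho_U-\rho)\Big|\le\kappa^{-2}\|\nabla(UK\varphi)\|\,\|\nabla\Pi(\rho_U-\rho)\|\le CD_* .
\]
Finally $K\varphi\ge0$, so \eqref{leg} and \eqref{moll} give
\[
\int(K\varphi)\big(U\rho-e^\cl(U)\big)\le\ctf\int\varphi\rho^{1+2/d}+CD_* .\qedhere
\]
\end{proof}

\section{Proof of main theorems}\label{s7}

We use the decomposition of Section~\ref{levels}. The constant $\beta$ depends only on $d$. It is chosen so that $|\sigma_0-L_0|\le\beta_0$, and so that the absorption in the next proof is possible.

\begin{lemma}\label{lower}
There is $c_0>0$, depending only on $d$, with the following property. Let $0\le\sigma\in C_c^\infty(\R^d)$, $U=(\sigma/L_0)^{2/d}$ and $M\ge1$. Let $\omega$ be a state with $\rho_\omega\le M\sigma$. If $d=1$, assume that $\rho_\omega=\sigma$. Then
\[
\Tr(-\Delta-U)\omega+\int e^\cl(U)\ge c_0\int_{\sigma>0}U\sigma\,\fm\Big(\frac{\rho_\omega}\sigma-1\Big)-CM\cW(\sigma).
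\]
\end{lemma}

\begin{proof}
By \eqref{polar} and \eqref{Dj},
\begin{equation}\label{IMS}
\Tr(-\Delta-U)\omega\ge\sum_j\Tr(-\Delta-U)\theta_j\omega\theta_j-CM\cW(\sigma).
\end{equation}
Consider $j=0$. Put $U_0=(\sigma_0/L_0)^{2/d}$, extended periodically, and $\tilde U=K_{\kappa_0}U_0$. Then $|\tilde U-U_0|\le C\beta$, and $\|\nabla\tilde U\|^2+\|\tilde U-U_0\|^2\le CD_0$.

Extend $\theta_0'$ periodically. Let $\tilde\omega$ be the sum of $\theta_0'P_{\tilde U}\theta_0'$ and all lattice translates of $\theta_0\omega\theta_0$. This is a periodic state, and $\rho_{\tilde\omega}-\rho_{\tilde U}=\theta_0^2(\rho_\omega-\rho_{\tilde U})$ on the cell. Its excess energy for $H_{\tilde U}$ is
\[
\cE(\tilde\omega)=\Tr H_{\tilde U}\theta_0\omega\theta_0+\int\theta_0^2e_{\tilde U}+\int|\nabla\theta_0'|^2\rho_{\tilde U}.
\]
Put $z=\theta_0^2(\rho_\omega-\sigma)$. Theorems~\ref{band}(i) and~\ref{stab}, together with $\fm(s+t)\le C(\fm(s)+t^2)$, give
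\[
\Tr H_{\tilde U}\theta_0\omega\theta_0+\int\theta_0^2e^\cl(\tilde U)\ge c\int\fm(z)-CD_0 ,
\]
where $c$ does not depend on $\beta$. If $d=1$, then $z=0$, and $\cE(\tilde\omega)\ge0$ takes the place of Theorem~\ref{stab}.

Replacing $\tilde U$ by $U_0$ changes the left side by $\int(\tilde U-U_0)z+O(D_0)$. For small $\beta$,
\[
|\tilde U-U_0||z|\le\tfrac c2\fm(z)+C|\tilde U-U_0|^2 .
\]
Since $\fm(z)\ge\theta_0^4\fm(\rho_\omega-\sigma)$, we obtain the case $j=0$ of
\[
\Tr(-\Delta-U)\theta_j\omega\theta_j+\int\theta_j^2e^\cl(U)\ge2c_0\int\theta_j^4U\sigma\,\fm\Big(\frac{\rho_\omega}\sigma-1\Big)-CD_j .
\]
The other cases follow by dilation. Now sum over $j$ and use \eqref{IMS} and \eqref{Dj}.
\end{proof}

\subsection{Proof of Theorem~\ref{main2}}

\begin{proof}
We begin with the lower bound. Write $\omega=\sum|v_i\rangle\langle v_i|$. Truncating the sum, cutting off and mollifying all preserve $0\le\omega\le1$. These operations approximate $v$ in $H^1$, and hence $|v|$ in $H^1$. So we may assume that $\rho_\omega\in C_c^\infty$. The bound then follows from Lemma~\ref{lower} with $\sigma=\rho_\omega$ and from the equality case of \eqref{leg}.

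For the upper bound, suppose first that $\rho=\sigma\in C_c^\infty$. Theorem~\ref{trial} and dilation give periodic states $\omega_j$ with density $\sigma_j$ such that
\[
\Tr(-\Delta)\theta_j\omega_j\theta_j\le\ctf\int\theta_j^2\sigma^{1+2/d}+CD_j .
\]
The operator $\omega=\sum_j\theta_j\omega_j\theta_j$ satisfies $0\le\omega\le1$ and $\rho_\omega=\sigma$. The bound follows from \eqref{Dj}.

In general, approximate $\sqrt\rho$ in $H^1$ by non-negative functions in $C_c^\infty$, and let $\omega_n$ be the states just constructed. A subsequence of $(1-\Delta)^{1/2}\omega_n(1-\Delta)^{1/2}$ converges weak-$*$ in the trace class. The limit defines a state, and the kinetic energy is lower semicontinuous under this convergence. The limiting state has density $\rho$, because $(1-\Delta)^{-1/2}f(1-\Delta)^{-1/2}$ is compact for $f\in C_c(\R^d)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main1}}

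\begin{proof}
Replacing $V$ by $\hbar^{-2}V$, we may take $\hbar=1$. Put $U=V_-$ and $\sigma=\rho^\cl(U)$, so that $\cW(\sigma)=L_0\int|\nabla V_-^{d/4}|^2$. Note that $V_+\sigma=0$. The variational principle, Theorem~\ref{main2} and \eqref{leg} give
\begin{equation}\label{onehalf}
\Tr(H_1)_-\ge\int U\sigma-T(\sigma)\ge\int e^\cl(U)-C\cW(\sigma).
\end{equation}
We will show that every state $\omega$, with density $\rho$, satisfies
\begin{equation}\label{coercive}
\Tr(-\Delta-U)\omega+\int e^\cl(U)\ge c\int(\rho-\sigma)^2(\rho+\sigma)^{2/d-1}-C\cW(\sigma).
\end{equation}
Applied to finite rank spectral projections increasing to $\one(H_1<0)$, this gives the other half of \eqref{sum}. Together with \eqref{onehalf} and Fatou's lemma it also gives \eqref{dens}.

To prove \eqref{coercive} we may assume that $\sigma\in C_c^\infty$, by approximating $\sqrt\sigma$ in $H^1$ and using Fatou's lemma. For $M\ge2$ put
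\[
\rho_1=\min(\rho,M\sigma),\qquad \sqrt{\rho_2}=\sqrt\rho-\sqrt{\rho_1},\qquad \Omega=\{\rho>M\sigma\},
\]
and let $\omega_i=\omega^{[\sqrt{\rho_i}]}$. Then $\rho_1+\rho_2\le\rho$ and $\cW(\rho_1)+\frac12\cW(\rho_2)\le\cW(\rho)+2M\cW(\sigma)$. By \eqref{polar} and the Lieb--Thirring inequality for $\omega_2$,
\[
\Tr(-\Delta)\omega\ge\Tr(-\Delta)\omega_1+\frac{c_{\rm LT}}2\int\rho_2^{1+2/d}-2M\cW(\sigma).
\]
Outside $\Omega$ we have $\rho=\rho_1$. On $\Omega$, Young's inequality gives
\[
U(\rho-\rho_1)\le\frac{c_0}4U\rho_1+CU\rho_2\le\Big(\frac{c_0}4M+C'\Big)U\sigma+\frac{c_{\rm LT}}4\rho_2^{1+2/d},
\]
with $C'$ independent of $M$. Fix $M$ so large that $\frac{c_0}4M+C'\le\frac{c_0}2(M-1)$. Since $\fm(\rho_1/\sigma-1)=M-1$ on $\Omega\cap\{\sigma>0\}$, Lemma~\ref{lower} applied to $\omega_1$ shows that the left side of \eqref{coercive} is at least
\[
\frac{c_0}2\int_{\sigma>0}U\sigma\,\fm\Big(\frac{\rho_1}\sigma-1\Big)+\frac{c_{\rm LT}}4\int\rho_2^{1+2/d}-C\cW(\sigma).
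\]
On $\Omega$, the sum of the two integrands is at least $c\rho^{1+2/d}$. Outside $\Omega$, it is at least $c(\rho-\sigma)^2\sigma^{2/d-1}$. This proves \eqref{coercive}.
\end{proof}

\subsection{Proof of Corollary~\ref{riesz} and Theorem~\ref{converse}}

\begin{proof}[Proof of Corollary~\ref{riesz}]
Put
\[
F(\mu)=\hbar^d\Tr(H_\hbar-\mu)_-,\qquad F_0(\mu)=L_1\int(V-\mu)_-^{1+d/2},\qquad R=F-F_0 .
\]
By Theorem~\ref{main1}, $|R|\le C\hbar^2$ for $\mu\le\nu$. The function $F$ is convex, and for $\mu\le\nu/2$ we have $0\le F_0''\le C_\nu\int(V-\nu)_-^{d/2}$. Taking difference quotients with step $\hbar$, we find that both one-sided derivatives of $R$ are $O(\hbar)$ for $\mu\le0$. This is the case $\gamma=0$.

For $0<\gamma\le1$, the remainder in \eqref{HR} equals $\gamma\hbar^{-d}\int_{-\infty}^0|\mu|^{\gamma-1}R'(\mu)\,d\mu$. On $(-\hbar,0)$ we use $|R'|\le C\hbar$. On $(-\infty,-\hbar)$ we integrate by parts and use $|R|\le C\hbar^2$. Each part of the integral is $O(\hbar^{1+\gamma})$.
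\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Put $\phi=e^{-V/2}$. Suppose that $\phi\in H^1$. Then $(V-\mu)_-\in H^1$ for all $\mu$, and
\[
\int_\R e^{-\mu}\int_{V<\mu}|\nabla V|^2(\mu-V)^{d/2-2}\,dx\,d\mu=4\,\Gamma\big(\tfrac d2-1\big)\|\nabla\phi\|_{L^2}^2 .
\]
Hence $V-\mu$ satisfies Assumption~\ref{ass} for almost every $\mu$, and Theorem~\ref{main1} gives the upper bound.

For the lower bound we use $\int(t-\mu)_-e^{-\mu}d\mu=e^{-t}$. The Feynman--Kac formula, Jensen's inequality and Plancherel's theorem give
\begin{align*}
(4\pi)^{d/2}\hbar^2I_\hbar&\ge\int\phi^2-\int\mathbb E\exp\Big(-\int_0^1V(x+\hbar b_s)\,ds\Big)dx\\
&\ge\int\phi^2-\mathbb E\int\Big(\int_0^1\phi(x+\hbar b_s)\,ds\Big)^2dx\\
&=\int|\hat\phi(q)|^2\int_0^1\!\!\int_0^1\mathbb E\big[1-\cos(\hbar q\cdot(b_s-b_t))\big]\,ds\,dt\,dq ,
\end{align*}
where $\hat\phi$ is the unitary Fourier transform. By Fatou's lemma, $\liminf_{\hbar\to0}I_\hbar\ge c\int q^2|\hat\phi(q)|^2dq$.
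\end{proof}

\end{document}
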